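\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{{\tt U}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Hartree equation beyond the pseudo-conformal law]
{Large solutions of the Hartree equation: scattering and focus crossing
beyond the pseudo-conformal law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
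For the repulsive Hartree equation with kernel $|x|^{-\gamma}$, the
pseudo-conformal law gives
$\|(x+it\nabla)\psi(t)\|_{L^2}^2=O(t^{2-\gamma})$. This bound is the origin
of the condition $\gamma>4/3$ in the large data scattering theory of Hayashi
and Tsutsumi. We improve it by a power of $t$ which depends only on the
dimension, for $1\le\gamma\le4/3$, $n\ge2$, and all data of finite energy and
variance. No smallness or symmetry is assumed. As a consequence, asymptotic
completeness in the weighted space $\Sigma$ holds for $\gamma>\gamma_*(n)$,
where $\gamma_*(n)<4/3$. In the same range we obtain the semi-classical limit
with harmonic potential through any number of nonlinear foci. For the
Schr\"odinger--Poisson system, we prove that modified scattering takes place
at an algebraic rate for every such solution, and that the $L^r$ norms decay
at the rate of free waves for $r$ close to $2$. The proof applies Serre's
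compensated integrability to planar projections of the mass--momentum tensor,
at all scales.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Hartree equation is the basic mean field model for quantum particles which
repel each other. In a harmonic trap, and with a small Planck constant $\e$,
it reads
\begin{equation}\label{eq:sc}
i\e\partial_tu^\e+\frac{\e^2}2\Delta u^\e=\frac{|x|^2}2u^\e
+\e^\alpha\big(|x|^{-\gamma}*|u^\e|^2\big)u^\e\quad;\quad u^\e_{\mid t=0}=f,
\end{equation}
with $x\in\R^n$, $n\ge2$. For $n=3$ and $\gamma=1$ this is the
Schr\"odinger--Poisson system. The trap sends the whole wave through the
origin at the times $\pi/2+k\pi$. Following the approach of \cite{CaIHP},
Carles, Mauser and Stimming \cite{CMS} showed that for $\alpha=\gamma>1$ each
focus crossing is described by the scattering operator of
\begin{equation}\label{eq:H}
i\partial_t\psi+\frac12\Delta\psi=\big(|x|^{-\gamma}*|\psi|^2\big)\psi,
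\end{equation}
provided that this operator is defined on
\[
\Sigma=\{\phi\in H^1(\R^n)\ ;\ x\phi\in L^2(\R^n)\}.
\]
For data of arbitrary size, this limited their theorem to $\gamma>4/3$. For
$\gamma=1$ they could only argue formally, because the behavior of large
solutions of \eqref{eq:H} was not known.

The large data theory in $\Sigma$ rests on the pseudo-conformal law of Ginibre
and Velo \cite{GV80}. For $\gamma<2$ it yields
\begin{equation}\label{eq:old}
\|J(t)\psi(t)\|_{L^2}^2=O(t^{2-\gamma})\quad\text{as }t\to+\infty,
\qquad J(t)=x+it\nabla,
\end{equation}
whereas this quantity is constant for free waves. Hayashi and Tsutsumi
\cite{HT} deduced scattering in $L^2$ for $1<\gamma<\min(4,n)$, and scattering
in $\Sigma$ for $4/3<\gamma<\min(4,n)$. Wave operators exist down to
$\gamma>1$ \cite{NO}, so what is missing is asymptotic completeness. The
exponent $4/3$ is where \eqref{eq:old} becomes supercritical: the growth which
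is invariant under the scaling of \eqref{eq:H} is $t^{\gamma/2}$, and
$2-\gamma>\gamma/2$ exactly when $\gamma<4/3$. For power nonlinearities the
same role is played by the Strauss exponent. Bellazzini, Forcella, Georgiev
and Ozawa \cite{BFGO} recently went below that exponent, by an amount which
tends to zero when the size of the data grows.

For $\gamma=1$ the asymptotics contain a logarithmic phase. Modified wave
operators were constructed in \cite{GO,GV00,Nak}, and small solutions were
described in \cite{HN}; see \cite{PX} for a recent approach. Time decay of
large solutions was studied in \cite{HO}. Xie \cite{Xie} recently proved, for
$n=3$, that every solution with data in $\Sigma$ has modified asymptotics in
$L^2$, with a remainder $o(1)$.

In this paper we improve the exponent in \eqref{eq:old}. There is $\kappa>0$,
\emph{depending only on the dimension}, such that every solution of
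\eqref{eq:H} with data in $\Sigma$ satisfies
\begin{equation}\label{eq:new}
\|J(t)\psi(t)\|_{L^2}^2=O(t^{2-\gamma-\kappa}),\qquad 1\le\gamma\le\frac43 .
\end{equation}
To our knowledge, no gain of a power was known for general data when
$\gamma<4/3$. With $\gamma_*=4/(3+\kappa)<4/3$, the consequences for arbitrary
data in $\Sigma$ are the following.

\medskip
\begin{center}
\begin{tabular}{l|c|c}
 & Previously & Here\\ \hline
$\gamma_*<\gamma<4/3$ & scattering in $L^2$ & scattering in $\Sigma$,\\
 & & all focus crossings in \eqref{eq:sc}\\ \hline
$\gamma=1$ & modified scattering & algebraic rate,\\
 & in $L^2$, no rate & sharp $L^r$ decay for $r$ near $2$
\end{tabular}
\end{center}
\medskip

In Section~\ref{sec:main}, we prove \eqref{eq:new} (Theorem~\ref{th:main}).

In Section~\ref{sec:short}, we show that for $\gamma_*<\gamma\le4/3$ the
scattering operator is a homeomorphism of $\Sigma$ (Theorem~\ref{th:scatt}).
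We then remove the smallness assumption of \cite{CMS} in this range
(Theorem~\ref{th:focus}).

In Section~\ref{sec:coulomb}, we treat the Coulomb kernel, and in particular
the Schr\"odinger--Poisson system (Theorem~\ref{th:coulomb}).

The number $\kappa$ given by the proof is small, and we do not reach the whole
range $\gamma>1$. Section~\ref{sec:disc} says what remains open.
Section~\ref{sec:cauchy} collects standard facts.

Let us describe the mechanism. After the pseudo-conformal transform there is a
monotone energy, whose dissipation is its kinetic part. A power gain follows
if the dissipation controls, on average, the distance of the energy to its
limit. The obstacle is that potential energy might be stored in dense clusters
of many different sizes, with little kinetic energy. We show that repulsion
forbids this.

Two ingredients are due to Serre. The first is compensated integrability for
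positive tensors \cite{Se18}. The second is its use for repulsive mean field
forces \cite{Se19}, through a positive stress tensor of Irving--Kirkwood type
\cite{IK}; see \cite{Wang,Kat} for recent applications to Vlasov equations.
Two difficulties arise here. The stress of a cluster may have rank two, so we
work with projections on planes. Also, the mass--momentum tensor of a
Schr\"odinger equation is not positive, as noted in \cite{Se18}. We therefore
match each length scale with a cube on which the quantum pressure is an
acceptable error. The final iteration is Widman's hole filling \cite{Wid}.

\begin{nota}
From now on $n\ge2$ and $1\le\gamma\le4/3$. We write $a\lesssim b$ for
$a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. In
Sections~\ref{sec:cauchy} and~\ref{sec:main}, all constants depend only on
$n$. Afterwards they may also depend on $\gamma$ and on the solution. We set
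$\U(t)=e^{i\frac t2\Delta}$, $\delta(r)=n(\frac12-\frac1r)$, and
$\F\phi(\xi)=\widehat\phi(\xi)=(2\pi)^{-n/2}\int e^{-ix\cdot\xi}\phi(x)dx$.
For a density $\rho\ge0$,
\[
P(\rho)=\iint\frac{\rho(x)\rho(y)}{|x-y|^\gamma}\,dx\,dy,\qquad
M(x,r)=\int_{B(x,r)}\rho .
\]
\end{nota}

\section{The Cauchy problem and the pseudo-conformal law}\label{sec:cauchy}

Let $W=|x|^{-\gamma}$ and $N(\phi)=(W*|\phi|^2)\phi$. The Hardy and
Cauchy--Schwarz inequalities give
\begin{gather}
\|W*|\phi|^2\|_{L^\infty}\lesssim
\|\phi\|_{L^2}^{2-\gamma}\|\nabla\phi\|_{L^2}^\gamma,\label{eq:hardy}\\
\|(W*(\phi_1\phi_2))\phi_3\|_{L^2}^2\le
\|W*|\phi_1|^2\|_{L^\infty}\|W*|\phi_3|^2\|_{L^\infty}\|\phi_2\|_{L^2}^2.
\nonumber
\end{gather}
Hence $N$ is Lipschitz on bounded subsets of $\Sigma$, and
\begin{equation}\label{eq:gradN}
\|\nabla N(\phi)\|_{L^2}\le3\|W*|\phi|^2\|_{L^\infty}\|\nabla\phi\|_{L^2}.
\end{equation}
Picard iteration and Gronwall's lemma then give the following facts.

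\begin{lem}\label{lem:cauchy}
Let $g\in L^1_{\rm loc}(\R;\R)$. The equation
\begin{equation}\label{eq:g}
i\partial_sv+\frac12\Delta v=g(s)N(v)
\end{equation}
has a unique maximal solution for each datum in $\Sigma$ prescribed at any
time. Its mass is conserved, and it can be continued as long as
$\|\nabla v\|_{L^2}$ stays bounded. Suppose that $v$ exists on a compact
interval $I$, that $g^\e\to g$ in $L^1(I)$, and that $v^\e(s_0)\to v(s_0)$ in
$\Sigma$ for some $s_0\in I$. Then the corresponding solutions $v^\e$ converge
to $v$ in $C(I;\Sigma)$.
\end{lem}

On intervals where $g$ is smooth, we have the energy identity
\begin{equation}\label{eq:energy}
\frac d{ds}\Big(\|\nabla v\|_{L^2}^2+gP(|v|^2)\Big)=g'P(|v|^2).
\end{equation}
In particular, the solutions of \eqref{eq:H} are global. So are those of
\eqref{eq:sc}, see \cite{CMS}.

If $\psi\in C(\R;\Sigma)$ solves \eqref{eq:H}, define $w$ by
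\begin{equation}\label{eq:pc}
\psi(t,x)=\frac{e^{i|x|^2/2t}}{(it)^{n/2}}\,w\Big(-\frac1t,\frac xt\Big),
\qquad t\ne0,
\end{equation}
where $(it)^{n/2}=|t|^{n/2}e^{\pm in\pi/4}$ for $\pm t>0$. Then $w$ solves
\eqref{eq:g} for $s\neq0$, with $g(s)=|s|^{\gamma-2}$, and
\begin{equation}\label{eq:pcF}
\U(-s)w(s)=\F\,\U(-t)\psi(t),\qquad s=-1/t .
\end{equation}
To study $t\to+\infty$ we use $v(s)=\overline{w(-s)}$, which solves the same
equation for $s>0$. We set
\[
\rho=\rho_s=|v(s)|^2,\qquad j=\operatorname{Im}(\bar v\nabla v),\qquad
K(s)=\|\nabla v(s)\|_{L^2}^2=\|J(1/s)\psi(1/s)\|_{L^2}^2 .
\]
By \eqref{eq:energy}, the function $\E(s)=s^{2-\gamma}K(s)+P(\rho_s)$ is
nondecreasing, and
\begin{equation}\label{eq:e}
e(s):=\E(s)-\E(0^+)=(2-\gamma)\int_0^s\sigma^{1-\gamma}K(\sigma)\,d\sigma .
\end{equation}
This is the pseudo-conformal law.

We also need the local conservation laws. In the sense of distributions,
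\begin{equation}\label{eq:laws}
\partial_s\rho+\dv j=0,\qquad
\partial_sj+\Div\mathcal R=\frac14\Delta\nabla\rho+g\,\mathbf f,
\end{equation}
where $\mathcal R=\operatorname{Re}(\nabla v\otimes\nabla\bar v)$ and
$\mathbf f=-\rho\nabla(W*\rho)$. Regularizing $W$ and symmetrizing, we have
for every test field $X$,
\begin{equation}\label{eq:force}
\langle\mathbf f,X\rangle=\frac\gamma2\iint
\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^{\gamma+2}}\rho(x)\rho(y)\,dx\,dy .
\end{equation}
Finally, let $d$ be the quadratic Wasserstein distance between densities of
equal mass. Since $\int|j|^2/\rho\le K$, the continuity equation gives
$d(\rho_\sigma,\rho_s)\le\int_\sigma^sK^{1/2}$; see
\cite[Theorem~8.3.1]{AGS}. By Cauchy--Schwarz and \eqref{eq:e},
\begin{equation}\label{eq:W2}
d(\rho_\sigma,\rho_s)^2\le2s^\gamma e(s),\qquad0<\sigma\le s .
\end{equation}

\section{A power gain in the pseudo-conformal estimate}\label{sec:main}

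\begin{theo}\label{th:main}
Let $n\ge2$. There exist $\kappa\in(0,1/2]$ and $C>0$, depending only on $n$,
such that for $1\le\gamma\le4/3$, every solution $\psi\in C(\R;\Sigma)$ of
\eqref{eq:H} satisfies
\[
\|J(t)\psi(t)\|_{L^2}^2\le C\Big(\|J(1)\psi(1)\|_{L^2}^2+P(|\psi(1)|^2)\Big)
\,t^{2-\gamma-\kappa},\qquad t\ge1 .
\]
\end{theo}

\begin{rema}
The estimate is uniform in the Planck constant. By rescaling $x$ and $\psi$,
it holds with the same $C$ and $\kappa$ for
$i\e\partial_t\psi+\frac{\e^2}2\Delta\psi=\lambda N(\psi)$, for all
$\e,\lambda>0$, with $x+i\e t\nabla$ and $\lambda P$ in place of $J(t)$
and $P$.
\end{rema}

\subsection{The energy at short distances}

We first measure the potential energy that a density can release by moving a
short distance. For $h\ge0$ and $\tau>0$, let
\begin{gather*}
W_h(r)=r^{-\gamma}\min\Big(1,\frac hr\Big),\qquad
V(x,h)=\int W_h(|x-y|)\rho(y)\,dy,\\
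a_\tau(x)=\sup_{h\ge0}\Big(V(x,h)-\frac{h^2}\tau\Big),\qquad
A_\tau(\rho)=\int a_\tau\rho .
\end{gather*}
The function $h\mapsto W_h(r)$ is nondecreasing, concave, and vanishes at
$0$. In particular it is subadditive, and $V(x,\lambda h)\le\lambda V(x,h)$
for $\lambda\ge1$. It follows that
\begin{equation}\label{eq:Aprop}
0\le A_\tau(\rho)\le P(\rho),\qquad
a_\tau\le a_{\lambda\tau}\le\lambda a_\tau\quad(\lambda\ge1).
\end{equation}
Theorem~\ref{th:main} is contained in the case $\sigma=s$ of the following
statement.

\begin{prop}\label{prop:decay}
There is $\kappa=\kappa(n)\in(0,1/2]$ such that
\[
\sigma^{2-\gamma}K(\sigma)+A_{s^\gamma}(\rho_\sigma)\lesssim\E(1)\,s^\kappa,
\qquad0<\sigma\le s\le1 .
\]
\end{prop}

The main step is the next estimate, which is proved in
Sections~\ref{sec:local} and~\ref{sec:sum}.

\begin{prop}\label{prop:key}
For every $\tau\ge64$,
\[
\int_2^3A_1(\rho_s)\,ds\lesssim\tau\int_1^4K(s)\,ds
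+\tau^{-1/27}\int_1^4A_\tau(\rho_s)\,ds .
\]
\end{prop}

To use it, we must compare different times.

\begin{lem}\label{lem:compare}
There is $C_0\ge1$ such that, if $\rho,\rho'$ have the same mass, finite
variance and finite energy $P$, then for all $\tau>0$,
\[
A_\tau(\rho')+P(\rho)-P(\rho')\le
C_0\Big(A_\tau(\rho)+\frac{d(\rho,\rho')^2}\tau\Big).
\]
\end{lem}

\begin{proof}
Given $x,x',y,y'$, put $r=|x-y|$, $r'=|x'-y'|$ and $l=|x-x'|+|y-y'|$, so that
$|r-r'|\le l$. For $h\ge0$ we have
\[
W_h(r')+r^{-\gamma}-r'^{-\gamma}\le C\big(W_h(r)+W_l(r)\big).
\]
Indeed, if $r\le2l$, the left side is at most $r^{-\gamma}\le2W_l(r)$. If
$r>2l$, then $r'\approx r$ and
$|r^{-\gamma}-r'^{-\gamma}|\lesssim lr^{-\gamma-1}$.

Let $\Gamma$ be an optimal coupling of $\rho$ and $\rho'$, and let $h=h(x')$
be bounded and measurable. We integrate against
$\Gamma(dx,dx')\Gamma(dy,dy')$, and use $W_l\le W_{|x-x'|}+W_{|y-y'|}$ and
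symmetry. Denoting by $V'$ the function $V$ associated with $\rho'$, we get
\[
\int V'(x',h(x'))\rho'(x')dx'+P(\rho)-P(\rho')\le
C\int\big(V(x,h(x'))+2V(x,|x-x'|)\big)d\Gamma .
\]
By \eqref{eq:Aprop}, $CV(x,h)\le C^2a_\tau(x)+h^2/\tau$. Also
$V(x,|x-x'|)\le a_\tau(x)+|x-x'|^2/\tau$. Subtract $\int h^2\rho'/\tau$ from
both sides and take the supremum over $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $D(s)=s^{2-\gamma}K(s)+A_{s^\gamma}(\rho_s)$. For $0<\sigma\le s$, apply
Lemma~\ref{lem:compare} with $\rho=\rho_s$, $\rho'=\rho_\sigma$ and
$\tau=4C_0s^\gamma$. By \eqref{eq:e}, \eqref{eq:W2} and \eqref{eq:Aprop},
\[
A_{s^\gamma}(\rho_\sigma)+\sigma^{2-\gamma}K(\sigma)+e(s)-e(\sigma)
\le4C_0^2D(s)+\frac12e(s).
\]
Letting $\sigma\to0$ gives $e(s)\lesssim D(s)$. Inserting this in the same
inequality,
\begin{equation}\label{eq:mono}
e(s)+\sigma^{2-\gamma}K(\sigma)+A_{s^\gamma}(\rho_\sigma)\lesssim D(s),
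\qquad0<\sigma\le s .
\end{equation}
In particular $D(1)\lesssim\int_2^3D\lesssim\int_2^3(K(s)+A_1(\rho_s))ds$.
Moreover $A_\tau(\rho_s)\le A_{\tau^\gamma}(\rho_s)\lesssim D(\tau)$ for
$s\le4\le\tau$. Proposition~\ref{prop:key} therefore yields
\[
D(1)\lesssim\tau\big(e(\tau)-e(1)\big)+\tau^{-1/27}D(\tau).
\]
The equation for $v$ is invariant under
$v\mapsto\lambda^{(n+\gamma-2)/4}v(\lambda s,\sqrt\lambda x)$. This change
replaces $D(s)$ and $e(s)$ by $\lambda^{3\gamma/2-2}D(\lambda s)$ and
$\lambda^{3\gamma/2-2}e(\lambda s)$. Hence we can fix $\tau$ and $C_1$,
depending only on $n$, so that
\[
D(s)\le C_1\big(e(\tau s)-e(s)\big)+\frac12D(\tau s)\qquad\text{for all }s>0 .
\]
Let $\Phi=D+C_1e$. By \eqref{eq:mono}, $\Phi\approx D$. Thus, for some
$c=c(n)\in(0,1)$,
\[
\Phi(s)\le\Phi(\tau s)-\frac12D(\tau s)\le(1-c)\Phi(\tau s).
\]
Choose $\kappa\in(0,1/2]$ with $1-c\le\tau^{-\kappa}$. Then
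$D(\tau^{-k})\lesssim\tau^{-k\kappa}D(1)\le\tau^{-k\kappa}\E(1)$ for
$k\in\N$, and \eqref{eq:mono} completes the proof.
\end{proof}

\subsection{A local estimate}\label{sec:local}

We use Serre's inequality \cite[Theorem~2.3]{Se18} in the following form. Let
$T$ be a bounded, compactly supported field of symmetric positive
semi-definite matrices on $\R^3$, whose row-wise divergence is integrable.
Then $\int\sqrt{\det T}\lesssim\|\Div T\|_{L^1}^{3/2}$.

Number the variables $0,1,2$, and write $\Div T=(D_0,D')$ with $D'\in\R^2$.
Apply the inequality to $L^{-1}T(L\,\cdot)L^{-1}$, where
$L=\operatorname{diag}(\lambda,1,1)$. This gives the bound
$\lambda^{1/2}(\lambda^{-1}\|D_0\|_{L^1}+\|D'\|_{L^1})^{3/2}$ for
$\int\sqrt{\det T}$. Optimizing in $\lambda$,
\begin{equation}\label{eq:serre}
\int\sqrt{\det T}\lesssim\|D_0\|_{L^1}^{1/2}\|D'\|_{L^1}.
\end{equation}

The next lemma says that a cluster pushes in at least two directions, however
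thin it is.

\begin{lem}\label{lem:rank}
Let $\rho=|\phi|^2$ with $\phi\in H^1$. Let $B$ be a cube of side $3b$, and
$m=\int_B\rho$. Then the second largest eigenvalue of
\[
\Theta_B=\frac\gamma2\iint_{B\times B}
\frac{(x-y)\otimes(x-y)}{|x-y|^{\gamma+2}}\rho(x)\rho(y)\,dx\,dy
\]
is $\gtrsim m^2b^{-\gamma}$.
\end{lem}

\begin{proof}
Let $\omega$ be a unit vector. The locally integrable function
\[
H(z)=(\omega\cdot\nabla)^2|z|=\frac{|z|^2-(\omega\cdot z)^2}{|z|^3}
\]
has Fourier transform $c_n(\omega\cdot\xi)^2|\xi|^{-n-1}$, with $c_n>0$. Since
$\gamma\ge1$,
\begin{align*}
\tr\Theta_B-\omega\cdot\Theta_B\omega
&\gtrsim b^{1-\gamma}\iint_{B\times B}H(x-y)\rho(x)\rho(y)\,dx\,dy\\
&\approx b^{1-\gamma}\int\frac{(\omega\cdot\xi)^2}{|\xi|^{n+1}}
\big|\widehat{\rho\one_B}(\xi)\big|^2d\xi .
\end{align*}
Plancherel's formula applies by density and the Hardy--Littlewood--Sobolev
inequality, because $\rho\in L^{2n/(2n-1)}$. We have
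$|\widehat{\rho\one_B}(\xi)|\gtrsim m$ for $|\xi|\le c/b$, so the last
integral is $\gtrsim m^2/b$. It remains to take for $\omega$ an eigenvector
for the largest eigenvalue.
\end{proof}

For a dyadic cube $Q$ of side $\ell$, let $Q^*=5Q$ be the concentric cube of
side $5\ell$, and set
\[
m_Q(s)=\int_{Q^*}\rho,\qquad K_Q(s)=\int_{Q^*}|\nabla v|^2,\qquad
F_Q(s)=\int_{Q^*}V(x,\ell)\rho(x)\,dx .
\]
Here and below, $V$, $M$ and $a_\tau$ are associated with $\rho_s$. We put
$\nu=(2-\gamma)/3\ge2/9$.

\begin{lem}\label{lem:local}
Let $b\in2^\Z$ with $b\le\ell$, and let $\mu>0$. Let $\theta:\R\to[0,1]$ be
Lipschitz and supported in $[1,4]$. Assume that $m_Q\le\mu$ on
$\{\theta>0\}$. Then
\[
\int_{\{\theta=1\}}\int_Q\frac{M(x,b)}{b^\gamma}\rho\,dx\,ds\lesssim
\Big(\frac b\ell\Big)^\nu\Big(\mathcal I+
\int_{\{\theta>0\}}\frac{\mu\,m_Q}{\ell^\gamma}\,ds\Big),
\]
where
\[
\mathcal I=\int_{\{\theta>0\}}
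\Big(K_Q+F_Q+\ell\big(b^{-2}+|\theta'|\big)\sqrt{m_QK_Q}\Big)ds .
\]
\end{lem}

\begin{proof}
Note that $g\approx1$ on $[1,4]$.

\emph{Step 1: a positive tensor.} Take $\chi\in C_c^\infty(Q^*;[0,1])$ with
$\chi=1$ on $3Q$ and $|\nabla^k\chi|\lesssim\ell^{-k}$ for $k\le2$. Define a
matrix-valued measure and a vector field, both supported in $Q^*$, by
\begin{align*}
\Theta&=\frac\gamma2\iint\min(\chi(x),\chi(y))
\frac{(x-y)\otimes(x-y)}{|x-y|^{\gamma+2}}
\Big(\int_0^1\delta_{y+t(x-y)}dt\Big)\rho(x)\rho(y)\,dx\,dy,\\
\Xi(x)&=\gamma\rho(x)\int\big(\chi(x)-\chi(y)\big)_+
\frac{x-y}{|x-y|^{\gamma+2}}\rho(y)\,dy .
\end{align*}
Apply \eqref{eq:force} to $\chi X$, and write
$\chi(x)=\min(\chi(x),\chi(y))+(\chi(x)-\chi(y))_+$, and similarly for
$\chi(y)$. This gives $\chi\mathbf f=-\Div\Theta+\Xi$. Since
$|\chi(x)-\chi(y)|\lesssim\min(1,|x-y|/\ell)$, we have
$\|\Xi\|_{L^1}\lesssim F_Q/\ell$. The space-time tensor
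\[
\mathcal T=\chi\begin{pmatrix}\rho&j^{\sf T}\\ j&\mathcal R\end{pmatrix}
+g\begin{pmatrix}0&0\\0&\Theta\end{pmatrix}
\]
is a sum of two positive semi-definite terms, the first being $\chi$ times the
real Gram matrix of $(v,-i\nabla v)$. By \eqref{eq:laws},
\[
\Div_{s,x}\mathcal T=\Big(j\cdot\nabla\chi,\
\mathcal R\nabla\chi+g\,\Xi+\frac14\chi\Delta\nabla\rho\Big).
\]

\emph{Step 2: projection.} Let $p:\R^n\to\R^2$ be the projection on one of the
coordinate planes. Fix $\varphi\in C_c^\infty(\R^2)$ with $\varphi\ge0$ and
$\varphi=1$ on $[-2,2]^2$. For a compactly supported distribution $u$ on
$\R^n$, let
\[
\Pi u(z)=b^{-2}\Big\langle u,\varphi\Big(\frac{z-p\,\cdot}b\Big)\Big\rangle,
\qquad z\in\R^2 .
\]
Let $T(s,z)$ be the $3\times3$ block of $\Pi\mathcal T$ indexed by time and by
the two chosen coordinates. The operator $\Pi$ commutes with the derivatives
in these coordinates, and annihilates the other spatial derivatives. So
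$\Div T$ consists of the corresponding components of $\Pi\Div\mathcal T$. At
each time, in $L^1(\R^2)$ and for $k=1,2$,
\begin{equation}\label{eq:Tbounds}
\begin{gathered}
\|T_{00}\|\lesssim m_Q,\qquad\|T_{0k}\|\lesssim\sqrt{m_QK_Q},\qquad
\|(\Div T)_0\|\lesssim\ell^{-1}\sqrt{m_QK_Q},\\
\|(\Div T)_k\|\lesssim\ell^{-1}(K_Q+F_Q)+b^{-2}\sqrt{m_QK_Q}.
\end{gathered}
\end{equation}
In the last bound we moved $\Delta$ onto $\chi\varphi$, and used $b\le\ell$
and $|\nabla\rho|\le2|v||\nabla v|$.

\emph{Step 3: upper bound for the determinant.} We cut time into pieces during
which a mass $O(\mu)$ enters the cube. Fix $\zeta\in C_c^\infty(\R)$ with
$\one_{[0,1]}\le\zeta\le\one_{[-1,2]}$, and let
\[
\Lambda(s)=\int_1^s\Big(|\theta'|+\ell^{-1}\sqrt{K_Q/\mu}\Big),\qquad
\theta_i=\theta\,\zeta(\Lambda-i),\quad i\in\Z .
\]
Almost everywhere,
$|\theta_i'|\lesssim\Lambda'\one_{\{\theta>0,\,|\Lambda-i|\le2\}}$. Write
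$\Div(\theta_iT)=(D_{i,0},D_i')$. From \eqref{eq:Tbounds} and $m_Q\le\mu$,
\[
\|D_{i,0}\|_{L^1}\lesssim\mu\int_1^4\Lambda'\one_{\{|\Lambda-i|\le2\}}ds
\lesssim\mu,\qquad\sum_i\|D_i'\|_{L^1}\lesssim\frac{\mathcal I}\ell .
\]
Whenever $\theta(s)=1$, one of the $\theta_i(s)$ equals $1$. Summing
\eqref{eq:serre} over $i$, we obtain
\begin{equation}\label{eq:upper}
\int_{\{\theta=1\}}\int_{\R^2}\sqrt{\det T}\,dz\,ds
\lesssim\sqrt\mu\,\frac{\mathcal I}\ell .
\end{equation}

\emph{Step 4: lower bound for the determinant.} Let $q$ range over the dyadic
subcubes of $Q$ of side $b$, and let $n_q=\int_{3q}\rho$. Taking Schur
complements,
\[
\det T\ge g^2\,T_{00}\det\big(p\,\Pi\Theta\,p^{\sf T}\big).
\]
If $z\in p(q)$, then $T_{00}(z)\ge b^{-2}n_q$. The cubes $3q$ are convex, lie
in $3Q$, and overlap at most $3^n$ times. Hence, as symmetric matrices,
\[
\Pi\Theta(z)\ge3^{-n}b^{-2}\sum_{q\,:\,z\in p(q)}\Theta_{3q}.
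\]
The function $\sqrt{\det}$ is superadditive on positive semi-definite
$2\times2$ matrices, so
\[
\int_{\R^2}\sqrt{\det T}\,dz\gtrsim\frac1b\sum_q\sqrt{n_q}\,
\sqrt{\det(p\,\Theta_{3q}\,p^{\sf T})}.
\]
The sum of the principal $2\times2$ minors of $\Theta_{3q}$ is at least the
product of its two largest eigenvalues. We sum over the coordinate planes, and
use Lemma~\ref{lem:rank} and \eqref{eq:upper}:
\begin{equation}\label{eq:52}
\int_{\{\theta=1\}}b^{-\gamma}\sum_qn_q^{5/2}\,ds
\lesssim\sqrt\mu\,\frac b\ell\,\mathcal I .
\end{equation}
Finally, for any $\lambda>0$,
\[
\int_QM(x,b)\rho\,dx\le\sum_qn_q^2\le
3^n\lambda\mu\,m_Q+(\lambda\mu)^{-1/2}\sum_qn_q^{5/2}.
\]
Take $\lambda=(b/\ell)^{\gamma+\nu}$. Since $1-(\gamma+\nu)/2=\nu$, the lemma
follows from \eqref{eq:52}.
\end{proof}

\subsection{Summation over the scales}\label{sec:sum}

We now prove Proposition~\ref{prop:key}. We may assume $v\ne0$. Let
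$\eta=\tau^{-1/6}\le1/2$. The letter $b$ ranges over $2^\Z$.

\emph{Choice of the cubes.} Let $\tau_b=\tau\min(1,b^4)$ and
\[
G(x,\ell)=\int\frac{\rho(y)\,dy}{(\ell+|x-y|)^{\gamma+1}} .
\]
The function $G$ decreases with $\ell$, while $\ell^{\gamma+1}G$ increases.
Define $\ell_b=\ell_b(s,x)>0$ as the unique solution of
\[
\ell_b=\tau_b\,G(x,\ell_b),
\]
and let $\lambda_b=\ell_b/b$. These radii have three properties.

(a) We have $\ell_b\le\ell_1$, with equality for $b\ge1$. The function
$x\mapsto\ell_b$ is $1$-Lipschitz, because $G(x',\ell+|x-x'|)\le G(x,\ell)$.

(b) We have
\begin{equation}\label{eq:b}
\ell_b^2/\tau_b\le V(x,\ell_b)\le V(x,\ell_1)\le4a_\tau(x).
\end{equation}
The first inequality holds because $\ell(\ell+r)^{-\gamma-1}\le W_\ell(r)$.
For the last one, take $h=\ell_1/2$ in the definition of $a_\tau$, and use the
first one with $b=1$.

(c) For $b\ge1$, $\lambda_{2b}=\lambda_b/2$. For $b\le1$, we have
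$\lambda_b^{\gamma+2}=\tau b^{2-\gamma}\ell_b^{\gamma+1}G(x,\ell_b)$, and
$\ell_b$ increases with $b$. Thus $\lambda_{2b}\ge2^{1/5}\lambda_b$ for
$b\le1/2$. Consequently, for all $L>0$,
\begin{equation}\label{eq:c}
\sum_{b\,:\,\lambda_b\ge L}\lambda_b^{-\nu}\lesssim L^{-\nu},\qquad
\sum_b\min(\lambda_b,\lambda_b^{-1})^\nu\lesssim1 .
\end{equation}

\emph{Large distances.} Split the integral defining $V(x,h)$ at
$|x-y|=\eta\ell_1/2$. The outer part is
$\lesssim h\eta^{-\gamma-1}G(x,\ell_1)=h\eta^{-\gamma-1}\ell_1/\tau$.
Maximizing in $h$ and using \eqref{eq:b}, we get
\[
a_1(x)\lesssim\sum_{b\le\eta\ell_1}\frac{M(x,b)}{b^\gamma}
+\eta^{-5}\tau^{-1}a_\tau(x).
\]
Therefore
\begin{equation}\label{eq:split}
A_1(\rho_s)\lesssim I_{\rm qu}(s)+I_{\rm cl}(s)+\eta A_\tau(\rho_s),
\end{equation}
where
\[
I_{\rm qu}=\int\sum_{\eta\ell_b<b\le\eta\ell_1}\frac{M(x,b)}{b^\gamma}\rho\,dx,
\qquad
I_{\rm cl}=\int\sum_{b\le\eta\ell_b}\frac{M(x,b)}{b^\gamma}\rho\,dx .
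\]

\emph{Quantum scales.} Consider a pair $(x,b)$ occurring in $I_{\rm qu}$, and
let $R=b/\eta$. Then $b<1$ and $R>\ell_b$, so $\tau b^4G(x,R)\le R$. Hence
\begin{equation}\label{eq:small}
b^{2-\gamma}M(x,2R)\lesssim\eta^{-4}.
\end{equation}
Poincar\'e's inequality on $B(x,R)$ gives
\[
\frac{M(x,b)}{b^\gamma}\lesssim\eta^{n-\gamma}\frac{M(x,R)}{R^\gamma}
+\eta^{-2}b^{2-\gamma}\int_{B(x,R)}|\nabla v|^2 .
\]
Since $R\le\ell_1$, the sum over $b$ of the first terms is
$\lesssim\eta^{n-\gamma}V(x,\ell_1)\lesssim\eta^\nu a_\tau(x)$. By Fubini's
theorem, the second terms contribute to $I_{\rm qu}$ at most
\[
\eta^{-2}\int|\nabla v(y)|^2\sum_{b\in\mathcal B(y)}b^{2-\gamma}M(y,b/\eta)\,dy .
\]
Here $\mathcal B(y)$ is the set of $b$ such that $(x,b)$ occurs for some
$x\in B(y,b/\eta)$. The terms of this sum increase geometrically with $b$, and
the last one is $\lesssim\eta^{-4}$ by \eqref{eq:small}. As $\eta^{-6}=\tau$,
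\begin{equation}\label{eq:qu}
I_{\rm qu}(s)\lesssim\tau K(s)+\eta^\nu A_\tau(\rho_s).
\end{equation}

\emph{Classical scales.} Fix $b$ and a dyadic cube $Q$ of side
$\ell\ge b/(2\eta)$, with center $x_Q$. Let
$\beta(s)=\tau_bG(x_Q,\ell)/\ell$. For $x\in Q^*$ we have
$G(x,\ell)\approx G(x_Q,\ell)$. By the monotonicity properties of $G$, the
number $\tau_bG(x,\ell)/\ell$ lies between $\ell_b/\ell$ and
$(\ell_b/\ell)^{\gamma+2}$.

We can therefore choose $\zeta_1\in C_c^\infty((0,\infty);[0,1])$, depending
only on $n$, such that $\zeta_1(\beta(s))=1$ whenever
$\ell\le\ell_b(s,x)<2\ell$ for some $x\in Q$. With $\zeta$ as in Step~3 above,
set
\[
\theta(s)=\theta_{b,Q}(s)=\zeta(s-2)\,\zeta_1(\beta(s)).
\]
When $\theta(s)>0$, we have $\beta(s)\approx1$. Hence $\ell_b\approx\ell$ on
$Q^*$, and $m_Q\le\mu:=C\ell^{\gamma+2}/\tau_b$.

We estimate the terms in Lemma~\ref{lem:local} at such times. By
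\eqref{eq:b},
\[
F_Q+\frac{\mu\,m_Q}{\ell^\gamma}\lesssim F_Q+\frac{\ell^2m_Q}{\tau_b}
\lesssim\int_{Q^*}a_\tau\rho .
\]
Since $1+b^{-2}\approx\sqrt{\tau/\tau_b}$, we also have
\[
\ell(1+b^{-2})\sqrt{m_QK_Q}\lesssim\tau K_Q+\frac{\ell^2m_Q}{\tau_b}.
\]
Next, $|\theta'|\lesssim1+|\beta'|$. The continuity equation shows that
$\beta$ is Lipschitz on $[1,4]$. Together with Cauchy--Schwarz and
$\beta\approx1$, it gives for every $x\in Q^*$
\begin{align*}
\ell^2|\beta'|^2&\lesssim
\Big(\tau_b\int\frac{|v||\nabla v|\,dy}{(\ell+|x_Q-y|)^{\gamma+2}}\Big)^2\\
&\lesssim Z_b(x):=\tau_b\,\ell_b(x)\int
\frac{|\nabla v(y)|^2\,dy}{(\ell_b(x)+|x-y|)^{\gamma+3}} .
\end{align*}
Thus $\ell|\beta'|\sqrt{m_QK_Q}\lesssim K_Q+\int_{Q^*}Z_b\rho$, and
Lemma~\ref{lem:local} becomes
\[
\int_{\{\theta=1\}}\int_Q\frac{M(x,b)}{b^\gamma}\rho\,dx\,ds\lesssim
\int_{\{\theta>0\}}\int_{Q^*}\lambda_b^{-\nu}
\big(\tau|\nabla v|^2+a_\tau\rho+Z_b\rho\big)dx\,ds .
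\]

We sum over $b$ and $Q$. If $s\in[2,3]$ and $b\le\eta\ell_b(s,x)$, then
$(s,x)$ is counted on the left, for the cube $Q\ni x$ with
$\ell\le\ell_b(s,x)<2\ell$. On the right, a given $(b,s,x)$ is counted a
bounded number of times, since $\ell\approx\ell_b(s,x)$. It is counted only if
$\lambda_b\ge c/\eta$. With
$w_b=\lambda_b^{-\nu}\one_{\{\lambda_b\ge c/\eta\}}$, we obtain
\begin{equation}\label{eq:cl0}
\int_2^3I_{\rm cl}\,ds\lesssim\int_1^4\!\!\int\sum_bw_b
\big(\tau|\nabla v|^2+a_\tau\rho+Z_b\rho\big)dx\,ds .
\end{equation}
By \eqref{eq:c}, $\sum_bw_b\lesssim\eta^\nu$.

It remains to estimate the term with $Z_b$. Fix $y$, and put $L=\ell_b(y)$ and
$r=|x-y|$. By (a), $\ell_b(x)\le L+r\le2(\ell_b(x)+r)$. Therefore
$w_b(x)\ell_b(x)\le b^\nu(L+r)^{1-\nu}$, and $L+r\gtrsim b$ whenever
$w_b(x)\ne0$. It follows that
\begin{align*}
\int\frac{\tau_bw_b(x)\ell_b(x)\rho(x)}{(\ell_b(x)+r)^{\gamma+3}}dx
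&\lesssim\frac{b^\nu\,\tau_bG(y,L)}{\max(L,b)^{1+\nu}}
=\frac{b^\nu L}{\max(L,b)^{1+\nu}}\\
&\le\min\big(\lambda_b(y),\lambda_b(y)^{-1}\big)^\nu .
\end{align*}
By \eqref{eq:c} and Fubini's theorem, $\sum_b\int w_bZ_b\rho\,dx\lesssim K$.
So \eqref{eq:cl0} gives
\begin{equation}\label{eq:cl}
\int_2^3I_{\rm cl}\,ds\lesssim
\int_1^4\big(\tau K(s)+\eta^\nu A_\tau(\rho_s)\big)ds .
\end{equation}
Since $\eta\le\eta^\nu\le\tau^{-1/27}$, Proposition~\ref{prop:key} follows
from \eqref{eq:split}, \eqref{eq:qu} and \eqref{eq:cl}. The proof of
Theorem~\ref{th:main} is complete. \qed

\section{Scattering and nonlinear focus below $4/3$}\label{sec:short}

In this section we assume
\[
\gamma_*:=\frac4{3+\kappa}<\gamma\le\frac43 .
\]
In particular $\gamma>1$, so $g(s)=|s|^{\gamma-2}$ is locally integrable.

\subsection{The scattering operator}

\begin{theo}\label{th:scatt}
Let $n\ge2$ and $\gamma_*<\gamma\le4/3$. For every solution
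$\psi\in C(\R;\Sigma)$ of \eqref{eq:H}, there exist $\psi_\pm\in\Sigma$ such
that
\[
\lim_{t\to\pm\infty}\|\U(-t)\psi(t)-\psi_\pm\|_\Sigma=0 .
\]
The maps $\psi(0)\mapsto\psi_\pm$ are homeomorphisms of $\Sigma$ onto itself,
and so is the scattering operator $S:\psi_-\mapsto\psi_+$.
\end{theo}

\begin{rema}
By \eqref{eq:pc} and Sobolev's inequality, it follows that
$\|\psi(t)\|_{L^r}\lesssim|t|^{-\delta(r)}$ for $2\le r\le\frac{2n}{n-2}$
($r<\infty$ if $n=2$). Together with \cite{HT}, the theorem gives asymptotic
completeness in $\Sigma$ for $\gamma_*<\gamma<\min(4,n)$.
\end{rema}

\begin{proof}
For $s\le1$ we have $P(\rho_s)\le\E(1)$, hence $M(x,r)\lesssim r^{\gamma/2}$.
We use this for $|x-y|>R$. For $|x-y|\le R$, we apply \eqref{eq:hardy} to a
smooth truncation of $v$ to $B(x,2R)$. This gives
\[
\|W*\rho_s\|_{L^\infty}\lesssim R^{2-\gamma}K(s)+R^{-\gamma/2}
\qquad\text{for all }R>0 .
\]
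So $\|W*\rho_s\|_{L^\infty}\lesssim K(s)^{\gamma/(4-\gamma)}$. By
Theorem~\ref{th:main}, $K(s)\lesssim s^{\gamma-2+\kappa}$, and therefore
\[
g(s)\|W*\rho_s\|_{L^\infty}\lesssim
s^{-1+\frac{(3+\kappa)\gamma-4}{4-\gamma}} .
\]
This is integrable at $0$, because $\gamma>\gamma_*$. By \eqref{eq:gradN} and
Gronwall's lemma, $K$ is bounded on $(0,1]$. By Lemma~\ref{lem:cauchy}, $v$
extends to $s=0$ as a solution in $\Sigma$. In view of \eqref{eq:pcF},
$\psi_+$ exists, and $\widehat{\psi_+}=\overline{v(0)}$.

Conversely, every $v(0)\in\Sigma$ gives a unique local solution. It extends to
all $s>0$ by \eqref{eq:energy}, since $g'<0$. Thus $v(1)\mapsto v(0)$ is a
bijection of $\Sigma$. It is continuous in both directions by
Lemma~\ref{lem:cauchy}. The map $\psi(0)\mapsto v(1)$ is also a homeomorphism.
Negative times are treated by considering $\overline{\psi(-t)}$.
\end{proof}

\subsection{Focus crossing}

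As in \cite{CaIHP,CMS}, let
\[
J^\e(t)=\frac x\e\sin t-i\cos t\,\nabla,\qquad
H^\e(t)=x\cos t+i\e\sin t\,\nabla .
\]

\begin{theo}\label{th:focus}
Let $n\ge2$, $\gamma_*<\alpha=\gamma\le4/3$ and $f\in\Sigma$, and let $u^\e$
solve \eqref{eq:sc}. For $k\in\N$, put $f_k=\F^{-1}S^k\F f$. Then for every
compact interval $I\subset(k\pi-\frac\pi2,k\pi+\frac\pi2)$ and every
$B^\e\in\{\mathrm{Id},J^\e,H^\e\}$,
\[
\sup_{t\in I}\Big\|B^\e(t)\Big(u^\e(t)-\frac{e^{-ink\pi/2}}{|\cos t|^{n/2}}
f_k\Big(\frac x{\cos t}\Big)e^{-i\frac{|x|^2}{2\e}\tan t}\Big)\Big\|_{L^2}
\xrightarrow[\e\to0]{}0 .
\]
At the foci, if $\psi_k$ is the solution of \eqref{eq:H} with asymptotic state
$S^k\F f$ at $-\infty$,
\[
e^{ink\pi/2}(i\e)^{n/2}\,u^\e\Big(\frac\pi2+k\pi,(-1)^k\e\,\cdot\Big)
\xrightarrow[\e\to0]{}\psi_k(0)\quad\text{in }\Sigma .
\]
\end{theo}

\begin{proof}
We assume only that $u^\e(0)\to f$ in $\Sigma$. We prove both statements for
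$k=0$, and we show that $e^{in\pi/2}u^\e(\pi,-\,\cdot)\to f_1$ in $\Sigma$.
The theorem then follows by induction, since $e^{in\pi/2}u^\e(t+\pi,-x)$
solves the same equation.

We use the lens transform \cite{Nie}. Define $w_0^\e$, $w_1^\e$ and $\psi^\e$
by
\begin{align*}
u^\e(t,x)&=\frac{e^{-ink\pi/2}}{|\cos t|^{n/2}}e^{-i\frac{|x|^2}{2\e}\tan t}\,
w_k^\e\Big(\e\tan t,\frac x{\cos t}\Big),&&|t-k\pi|<\frac\pi2,\\
u^\e(t,x)&=\frac1{(i\e\sin t)^{n/2}}e^{i\frac{|x|^2}{2\e}\cot t}\,
\psi^\e\Big(-\frac{\cot t}\e,\frac x{\e\sin t}\Big),&&0<t<\pi .
\end{align*}
A direct computation shows that $w_k^\e$ and $\psi^\e$ solve \eqref{eq:g},
with respective coefficients
\[
(\e^2+s^2)^{\frac{\gamma-2}2}\qquad\text{and}\qquad
(1+\e^2s^2)^{\frac{\gamma-2}2}.
\]
These converge in $L^1(-1,1)$ to $|s|^{\gamma-2}$ and to $1$. Comparing the
two definitions gives
\begin{equation}\label{eq:match}
\psi^\e(t,x)=\frac{e^{i|x|^2/2t}}{(it)^{n/2}}\,
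w_k^\e\Big(-\frac1t,-\frac xt\Big),
\end{equation}
with $k=0$ for $t<0$ and $k=1$ for $t>0$. This is \eqref{eq:pc} up to a
reflection.

We apply Lemma~\ref{lem:cauchy} three times. First, $w_0^\e\to w_0$ in
$C([-1,1];\Sigma)$, where $w_0$ solves the limit equation with $w_0(0)=f$. The
operators $J^\e$ and $H^\e$ act on $w_0^\e$ as $-i\nabla$ and $x+is\nabla$,
and $\e\tan t\to0$ uniformly on $I$. This proves the first statement.

Next, by \eqref{eq:pcF}, the solution of \eqref{eq:H} associated with $w_0$
through \eqref{eq:match} has asymptotic state $\F f$ at $-\infty$. Thus
$\psi^\e(-1)\to\psi_0(-1)$, and $\psi^\e\to\psi_0$ in $C([-1,1];\Sigma)$. At
time $0$, this is the second statement.

Finally, $w_1^\e(-1)\to w_1(-1)$, where $w_1$ is associated with $\psi_0$
through \eqref{eq:match} for $t>0$. By Theorem~\ref{th:scatt}, $w_1$ is a
solution on the closed interval $[-1,0]$, and $w_1(0)=\F^{-1}S\F f=f_1$.
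Hence $e^{in\pi/2}u^\e(\pi,-\,\cdot)=w_1^\e(0)\to f_1$ in $\Sigma$.
\end{proof}

\section{The case $\gamma=1$ and the Schr\"odinger--Poisson system}
\label{sec:coulomb}

\begin{theo}\label{th:coulomb}
Let $n\ge2$ and $\gamma=1$, and let $\psi\in C(\R;\Sigma)$ solve
\eqref{eq:H}. There exists $\psi_+\in L^2$ such that, with
$V_+=|x|^{-1}*|\widehat{\psi_+}|^2$ and for $t\ge1$,
\begin{equation}\label{eq:rate}
\Big\|\psi(t)-\frac1{(it)^{n/2}}\,
e^{i\frac{|x|^2}{2t}-iV_+(x/t)\log t}\,
\widehat{\psi_+}\Big(\frac xt\Big)\Big\|_{L^2}\lesssim t^{-\kappa^2/8}.
\end{equation}
Moreover, for $2\le r<\frac{2n}{n-\kappa}$, we have $\widehat{\psi_+}\in L^r$
and
\begin{equation}\label{eq:Lr}
\lim_{t\to+\infty}t^{\delta(r)}\|\psi(t)\|_{L^r}=\|\widehat{\psi_+}\|_{L^r}.
\end{equation}
\end{theo}

\begin{rema}
For $n=3$, the convergence to zero in \eqref{eq:rate} is Xie's theorem
\cite{Xie}. The new points are the rate, whose exponent does not depend on the
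solution, and the sharp decay \eqref{eq:Lr}. The comparison with a frozen
phase in Step~3 below is in the spirit of \cite{TY} and \cite{Xie}.
\end{rema}

\begin{proof}
By Proposition~\ref{prop:decay}, for $0<\sigma\le s\le1$,
\begin{equation}\label{eq:in}
K(s)\lesssim s^{\kappa-1},\qquad A_s(\rho_\sigma)\lesssim s^\kappa .
\end{equation}

\emph{Step 1: the density.} We have
$\|\nabla\rho_s\|_{L^1}+\|j(s)\|_{L^1}\lesssim s^{(\kappa-1)/2}$. Let
$\sigma\in[s/2,s]$, and mollify $\rho_s$ and $\rho_\sigma$ at the scale
$\sqrt s$. This changes them by $O(s^{\kappa/2})$ in $L^1$. By the continuity
equation, the mollified densities also differ by $O(s^{\kappa/2})$ in $L^1$.
Interpolating with the Sobolev inequality for $W^{1,1}$, we get
\[
\|\rho_s-\rho_\sigma\|_{L^{r/2}}\lesssim s^{\kappa/2-\delta(r)},\qquad
2\le r\le\frac{2n}{n-1}.
\]
Summing over dyadic intervals, $\rho_s$ has a limit $\rho_0$ in $L^{r/2}$
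whenever $\delta(r)<\kappa/2$, that is $r<2n/(n-\kappa)$. Also
\begin{equation}\label{eq:L1}
\|\rho_s-\rho_0\|_{L^1}\lesssim s^{\kappa/2}.
\end{equation}

\emph{Step 2: the potential.} Fix $s\le1$, and let $h=s^{\kappa/4}\ge s$.
Write $|x|^{-1}=W^\sharp+W^\flat$, with $W^\sharp=e^{-|x|/h}/|x|$. Then
\[
0\le W^\sharp\le W_h(|x|),\qquad0\le W^\flat\le h^{-1},\qquad
|\nabla W^\flat|\le h^{-2}.
\]
By \eqref{eq:in}, for $0<\sigma\le s$,
\[
\int(W^\sharp*\rho_\sigma)\rho_\sigma\le A_h(\rho_\sigma)+h\|v\|_{L^2}^2
\lesssim h^\kappa .
\]
By Fatou's lemma, the bound also holds for $\sigma=0$. The kernel $W^\sharp$
is positive definite, being a mixture of Gaussians. So
$\int(W^\sharp*\rho_\sigma)\rho_{\sigma'}\lesssim h^\kappa$ for all
$\sigma,\sigma'\in[0,s]$. Let $Y=W^\flat*\rho_0$. Using \eqref{eq:L1}, we find
\begin{equation}\label{eq:Y}
\int|W*\rho_\sigma-Y|\,\rho_{\sigma'}\lesssim h^\kappa+h^{-1}s^{\kappa/2}
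\lesssim s^{\kappa^2/4},\qquad\sigma,\sigma'\in[0,s].
\end{equation}

\emph{Step 3: the phase.} For $\sigma\in[s/2,s]$, let
$z(\sigma)=e^{-iY\log(\sigma/s)}v(s)$. Since $\kappa\le1/2$,
\[
\|\nabla z(\sigma)\|_{L^2}\lesssim s^{(\kappa-1)/2}+h^{-2}
\lesssim s^{(\kappa-1)/2}.
\]
We have $2|v(\sigma)||z(\sigma)|\le\rho_\sigma+\rho_s$, so \eqref{eq:Y} gives
\[
\Big|\frac d{d\sigma}\langle v,z\rangle\Big|\le
\|\nabla v\|_{L^2}\|\nabla z\|_{L^2}
+\frac1\sigma\int|W*\rho_\sigma-Y||v||z|\lesssim s^{-1+\kappa^2/4}.
\]
The functions $v$ and $z$ have the same constant $L^2$ norm, and agree at time
$s$. Hence $\|v(\sigma)-z(\sigma)\|_{L^2}^2\lesssim s^{\kappa^2/4}$.

Let $V_+=W*\rho_0$, which is finite almost everywhere. By
$|e^{ia}-e^{ib}|^2\le2|a-b|$ and \eqref{eq:Y}, we may replace $Y$ by $V_+$ in
$z$, with an error of the same size. Therefore
\[
\big\|e^{iV_+\log\sigma}v(\sigma)-e^{iV_+\log s}v(s)\big\|_{L^2}
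\lesssim s^{\kappa^2/8},\qquad s/2\le\sigma\le s .
\]
Summing over dyadic intervals, $e^{iV_+\log s}v(s)=v_0+O(s^{\kappa^2/8})$ in
$L^2$, with $|v_0|^2=\rho_0$. Set $\widehat{\psi_+}=\overline{v_0}$. By
\eqref{eq:pc}, this is \eqref{eq:rate}, and Step~1 gives \eqref{eq:Lr}.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{The role of the assumptions}
The repulsive sign is used twice: in the positivity of $\E$, and in that of
the stress $\Theta$. It cannot be dropped, since the attractive equation has
standing waves. The condition $\gamma\ge1$ is essential in
Lemma~\ref{lem:rank}. For $\gamma<1$, a density can concentrate on a segment
with bounded energy, and its stress then tends to a matrix of rank one.

\subsection{What remains open}
The constant $\kappa$ is effective, but it comes from a hole filling argument.
It is very small, and we have not computed it. Theorem~\ref{th:scatt} shows
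that $4/3$ is not a threshold for the equation, whatever the size of the data.
It does not decide whether asymptotic completeness in $\Sigma$ holds for
$1<\gamma\le\gamma_*$.

For $\gamma=1$, we do not prove that $\psi_+\in\Sigma$, nor that smooth
localized solutions decay like $t^{-n/2}$ in $L^\infty$. In particular, we do
not construct the modified scattering operator on $\Sigma$ which appears in
the formal computation of \cite{CMS} for $\alpha=\gamma=1$.

\end{document}
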